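# A Floer-theoretic obstruction to minimal vector fields on 3-manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M$ be a closed, connected 3-manifold, oriented by a volume form $\Omega$, and let $v$ be a smooth vector field whose flow preserves $\Omega$. Call $v$ *exact* if the closed 2-form $\omega=\Omega(v,\cdot)$ can be written as $d\upsilon$. On a rational homology sphere this is automatic. Call $v$ *minimal* if every orbit is dense. A uniquely ergodic $v$ is minimal, since a proper closed invariant set would carry a second invariant measure.

Taubes [T1] proved that an exact, uniquely ergodic field has $s_v=\int_M\upsilon\wedge\omega=0$, and he remarked on the scarcity of examples. This paper gives a topological reason for that scarcity. It applies to all exact minimal fields, whatever the value of $s_v$.

Let $\mathbb F=\mathbb Z/2$, and let $HM(M)$ be the reduced monopole Floer cohomology of Kronheimer and Mrowka [KM1] with coefficients in $\mathbb F$. This is a finite dimensional module over $\mathbb F[U]\otimes\Lambda^*(H_1(M;\mathbb Z)/\text{torsion})$, graded by the homotopy classes of oriented plane fields on $M$. A rational homology sphere with $HM(M)=0$ is called an *L-space*.

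**Theorem 1**: *If $v$ is exact and minimal, then the module $HM(M)$ has a direct summand isomorphic to $\mathbb F$, in the grading given by a plane field transverse to $v$. In particular, every smooth volume preserving flow on an L-space has a non-empty, proper, closed invariant set.*

The double branched covers of alternating knots are L-spaces [OS2], [KLT], and infinitely many of them are hyperbolic. Thus infinitely many hyperbolic 3-manifolds carry no minimal, and so no uniquely ergodic, volume preserving flow. The last section describes a minimal field on a homology sphere with $HM(M)=\mathbb F$. The few known minimal flows in dimension three are listed in [GMP, §7].

The closest earlier result is that of Fish and Hofer [FH]. They proved that the flow on a compact regular energy level in $\mathbb R^4$ is never minimal, and Prasad [P] showed that its proper closed invariant sets have dense union. These arguments obtain holomorphic curves from a special ambient symplectic manifold. No ambient manifold is assumed here. The intersection argument in Section 3 adapts an idea from [FH].

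On a rational homology sphere, a taut foliation also forces $HM(M)\neq0$ [KMOS], and Lin [L] observed that it forces a summand $\mathbb F$. Minimal fields turn out to obey the other familiar constraints on taut foliations too.

**Theorem 2**: *Suppose that $v$ is exact and minimal.*

- *$M$ is aspherical, and no finite cover of $M$ is an L-space.*
- *The Euler class of $TM/v$ has absolute value at most $2g-2$ on any embedded, closed, oriented surface of genus $g\ge1$.*
- *The homotopy class of $v$ as a nowhere zero field lies in a set that depends only on $M$ and has at most $\dim HM(M)$ elements.*

The first bullet contains the volume preserving case of Gottschalk's conjecture on $S^3$. Nothing is claimed here about fields that are not exact, or that preserve no volume form.

The proof uses a version of the Seiberg-Witten equations that has a distinguished solution. Section 3 uses minimality to restrict the instantons of bounded energy that are asymptotic to this solution. Section 4 shows, for any exact field, that instantons of unbounded energy can be ignored. The two theorems are deduced in Section 5.

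## 2. The Seiberg-Witten equations

Assume from now on that $v$ is exact and nowhere zero. Fix a 1-form $\lambda$ with $\lambda(v)=1$ and an $\omega$-compatible complex structure $j$ on $\ker\lambda$. Write $K^{-1}$ for the resulting line bundle. Fix a closed 2-form $\varpi$ that represents $\pi c_1(K^{-1})$, with $\varpi=0$ if this class is torsion.

The equations depend on a parameter $p=(r,R,\sigma)$ with $r\ge R\ge R_0$ and $|\sigma|\le\sigma_0$. Here $R_0$ is a large constant and $\sigma_0$ a small one. Put $n=r/R$ and

$$\omega_p=\omega+\sigma\,d\lambda-r^{-1}\varpi,\qquad g_p=\lambda^2+n\,\omega_p(\cdot,j\,\cdot).\tag{2.1}$$

In this formula $j$ annihilates the vector field $v_p$ that spans $\ker\omega_p$ and has $\lambda(v_p)=1$. Then $*\lambda=n\omega_p$, so $v_p$ has divergence zero. Throughout, $c_0\ge1$ denotes a constant that is independent of $p$ and of the solution at hand. It may increase from line to line.

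Use the $\mathrm{Spin}_{\mathbb C}$ structure with spinor bundle $\mathbb S=\mathbb C\oplus K^{-1}$ and $\mathrm{cl}(\lambda)=\mathrm{diag}(i,-i)$. The Clifford conventions are those of [T1]. Write spinors as $\psi=(\alpha,\beta)$ and put $\psi_0=(1,0)$. As $v_p$ has divergence zero, there is a unique $\mathrm{Spin}_{\mathbb C}$ connection $A_p$ whose Dirac operator annihilates $\psi_0$. Write the curvature of its determinant as $-2i\varpi_p$. The following hold uniformly in $p$:

- $g_p$, $\lambda$ and $A_p$ have bounded geometry, and $M$ has volume at most $c_0n$.
- $\varpi_p-\varpi$ has an anti-derivative that is $C^1$ bounded with respect to a fixed metric.
- A 2-form that is bounded with respect to a fixed metric has bounded $L^2$ norm with respect to $g_p$.

To see the first, rescale the transverse coordinates of a flow box by $n^{1/2}$. For the second, compute in the frame $(v_p,n^{-1/2}e_1,n^{-1/2}e_2)$. The determinant of $A_p$ differs from the projected Levi-Civita connection on $K^{-1}$ by a constant multiple of $i{*d\lambda}$, and both are affine functions of $n^{-1}$. The third holds because such a form has pointwise norm at most $c_0n^{-1/2}$.

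For a real 1-form $a$, let $D_a$ be the Dirac operator of $A_p-ia$. Define the real 1-form $q(\psi)$ by $\langle q(\psi),b\rangle=\langle\psi,-i\,\mathrm{cl}(b)\psi\rangle$. The equations are

$$*da=R(\lambda-q(\psi)),\qquad D_a\psi=0.\tag{2.2}$$

These are the Seiberg-Witten equations perturbed by the exact form $r\omega_p+\varpi_p$. When $n=1$ they are those of [T1] with a particular choice of the lower order terms. They always have the *trivial* solution $\mathfrak o=(0,\psi_0)$. Their solutions are the critical points of the *action*

$$\mathfrak a=\int_M a\wedge\omega_p-\frac1{2r}\int_M a\wedge da-\frac1n\int_M\langle\psi,D_a\psi\rangle .$$

The following notation is used on both $M$ and $\mathbb R\times M$. Let $F=da$ and $\nabla\alpha=d\alpha-ia\alpha$, and set

$$w=1-|\alpha|^2,\qquad \theta=\mathrm{Im}(\bar\alpha\nabla\alpha),\qquad u=|\nabla\alpha|^2+Rw^2+R^{-1}|F|^2,$$

$$G=F+d\theta=\mathrm{Im}(\overline{\nabla\alpha}\wedge\nabla\alpha)+wF.\tag{2.3}$$

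The 2-form $G$ is exact and $|G|\le c_0u$. On $M$, define

$$\mathcal E=\int_Mu,\qquad E=\int_M\lambda\wedge G,\qquad \mathfrak{cs}=\int_Ma\wedge(da+2\varpi).$$

Since $D_a(\alpha\psi_0)=\mathrm{cl}(\nabla\alpha)\psi_0$, the action can be rewritten as

$$\mathfrak a=\int_M(a+\theta)\wedge\omega+\sigma E-\frac1r\Big(\frac12\mathfrak{cs}+\int_M\theta\wedge\varpi\Big)-\mathfrak b,\tag{2.4}$$

where $\mathfrak b=n^{-1}\mathrm{Re}\int_M\langle\beta,\,2D_a(\alpha\psi_0)+D_a\beta\rangle$.

Now take $R=r$, so that $n=1$, and let $s$ be the first coordinate on $\mathbb R\times M$. Two geometries are needed. The *$\sigma$-cylinder* has constant parameter $p=(r,r,\sigma)$. The *$\sigma$-ramp*, for $\sigma>0$, has parameter $p(s)=(r,r,\sigma\varsigma(s))$. Here $\varsigma$ is a fixed non-decreasing function that equals 0 for $s\le0$ and 1 for $s\ge1$.

In either case, the metric $ds^2+g_p$ and the form $\hat\omega=ds\wedge\lambda+\omega_p$ define an almost Hermitian structure. There is again a unique connection whose Dirac operator $\mathcal D$ annihilates $\psi_0$. Relative to it, and in temporal gauge, the equations on $\mathbb R\times M$ are

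$$\dot a+*da=r(\lambda-q(\psi)),\qquad \mathcal D_a\psi=0.\tag{2.5}$$

These also have the trivial solution. An *instanton* is a solution along which $\mathfrak a$ is bounded. By the compactness theorem of [KM1, §5], its translates towards either end subconverge to solutions of (2.2). Its *drop* is $\Delta=\lim_{s\to\infty}\mathfrak a-\lim_{s\to-\infty}\mathfrak a$. For an instanton, put

$$\mathcal E(t)=\int_{\mathbb R\times M}e^{-\epsilon|s-t|}u,\qquad \mathcal E^*(t)=\sup_{t'\le t}\mathcal E(t').$$

The small constants $\epsilon$ and $\epsilon_*$ are fixed in Section 3.

Changing the signs of $\Omega$, $v$ and $\lambda$ simultaneously will be called *reversing the orientation*. This leaves (2.2) and the oriented plane field $\ker\lambda$ unchanged, and it reverses the direction of $s$ on the cylinder.

**Proposition 2.1**: *Suppose that $v$ is minimal. After reversing the orientation if necessary, the following is true. Fix $A\ge1$ and then a sufficiently small $\sigma>0$. There exists $t_*<0$ such that, for all sufficiently large $r$:*

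- *An instanton on the $\sigma$-cylinder with $\Delta\le A$ that converges to $\mathfrak o$ as $s\to+\infty$ is trivial.*
- *No instanton on the $\sigma$-ramp with $\Delta\le A$ has $\mathcal E^*(t_*)=\epsilon_*$.*

This is the only place where minimality enters the proof of Theorem 1.

## 3. Proof of Proposition 2.1

The first four lemmas do not assume minimality. In the first, $\chi=1$ for a solution of (2.2), and $\chi=e^{-\epsilon|s-t|}$ for an instanton.

**Lemma 3.1**: *If $R_0$ is large and $\epsilon$ is small, then solutions of (2.2) and instantons obey*

- $|\psi|^2\le1+c_0R^{-1}$.
- $\int\chi(|\nabla\beta|^2+R|\beta|^2)\le c_0R^{-1}\int\chi|\nabla\alpha|^2$.
- $\mathcal E\le c_0E$ *and* $\mathcal E\le c_0r$ *for a solution of (2.2);* $\ \mathcal E(t)\le c_0\int\chi\,G\wedge\hat\omega$ *for an instanton.*

*Proof of Lemma 3.1*: The Weitzenböck formula gives

$$\tfrac12d^*d|\psi|^2+R|\psi|^2(|\psi|^2-1)\le c_0|\psi|^2,$$

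and the maximum principle gives the first bullet. The $K^{-1}$ component of the Weitzenböck formula reads

$$\nabla^*\nabla\beta+R(1+|\psi|^2)\beta=O(|\nabla\alpha|+|\nabla\beta|+|\beta|).$$

There is no undifferentiated $\alpha$ on the right, because $\psi_0$ is harmonic. Pair with $\chi\beta$ and integrate to get the second bullet.

The Dirac equation gives $|\bar\partial\alpha|\le c_0(|\nabla\beta|+|\beta|)$, where $\bar\partial\alpha$ is the $(0,1)$ part of $\nabla\alpha$ on $\mathbb R\times M$. By (2.3) and the curvature equation,

$$*(G\wedge\hat\omega)=|\nabla\alpha|^2-2|\bar\partial\alpha|^2+Rw(w+|\beta|^2).\tag{3.1}$$

For a solution of (2.2), the same formula holds with $*(\lambda\wedge G)$ on the left. By the first two bullets, $\int\chi(|\nabla\alpha|^2+Rw^2)$ is at most twice the integral of $\chi$ times (3.1).

It remains to bound $F$. Note that $|\lambda-q(\psi)|\le c_0(|w|+|\beta|)$, which suffices on $M$. For an instanton,

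$$\int\chi|F|^2=\int\chi|\dot a+*da|^2+\int_{\mathbb R}\chi'\int_Ma\wedge da .$$

The last term is at most $c_0\epsilon\int\chi|F|^2$, and so can be absorbed. Finally, on $M$ we have $E=R\int(w+|\beta|^2)+\int d\lambda\wedge\theta\le c_0(r+\mathcal E^{1/2})$, and so $\mathcal E\le c_0r$. ∎

The number $\epsilon$ is now fixed.

**Lemma 3.2**: *If $\epsilon_*$ is small and $r$ is large, then an instanton with $\mathcal E^*(t)\le\epsilon_*$ obeys $\mathcal E(t')\le c_0e^{-\epsilon(t-t')}\mathcal E(t)$ for all $t'\le t$. In particular, an instanton with $\sup_t\mathcal E(t)\le\epsilon_*$ is trivial.*

*Proof of Lemma 3.2*: Let $\varphi$ be a Lipschitz function with compact support in a coordinate cube, and let $\mathcal U$ be the integral of $u$ over the cube. The main claim is that each component of $G$ obeys

$$\Big|\int\varphi\,G_{12}\Big|\le c_0(\mathcal U^{3/2}+r^{-1/2}\mathcal U),\tag{3.2}$$

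where the constant depends on the support and the Lipschitz norm of $\varphi$. This is a Jacobian estimate in the spirit of [JS].

Write the coordinates as $(x,y)\in\mathbb R^2\times\mathbb R^2$. Put $f(y)=\int\varphi G_{12}\,dx$ and $\mathcal U(y)=\int u\,dx$. As $G$ is closed, $\|df\|_{L^1}\le c_0\mathcal U$, and so $\|f\|_{L^2}\le c_0\mathcal U$. Fix a small $\delta>0$. The set where $\mathcal U(y)\ge\delta$ has measure at most $\mathcal U/\delta$. It therefore contributes at most $c_0\mathcal U^{3/2}$ to $\int|f|$.

Now consider a slice with $\mathcal U(y)<\delta$. By the coarea formula, $|\alpha|$ has a regular value $\rho\in(\frac12,\frac34)$ whose level set has length at most $c_0r^{-1/2}$. The set $W=\{|\alpha|\le\rho\}$ has area at most $c_0r^{-1}$. So each component of $W$ that meets the support of $\varphi$ has diameter at most $c_0r^{-1/2}$. Put

$$G'=F+d\big(\theta/\max(\rho^2,|\alpha|^2)\big).$$

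This form vanishes off $W$ and obeys $|G'|\le c_0u$. Its integral over such a component lies in $2\pi\mathbb Z$, and so is zero if $\delta$ is small. Hence $|\int\varphi G'|\le c_0r^{-1/2}\mathcal U(y)$. Also,

$$\Big|\int\varphi(G-G')\Big|\le c_0\int|w||\nabla\alpha|\le c_0r^{-1/2}\mathcal U(y).$$

This proves (3.2).

Use the third bullet of Lemma 3.1 at $t'$, with a partition of unity that is periodic in $s$. Apply (3.2) on the cubes that lie in $\{s\le t\}$. The result is

$$\mathcal E(t')\le c_0(\epsilon_*^{1/2}+r^{-1/2})\,\mathcal E(t')+c_0e^{-\epsilon(t-t')}\mathcal E(t).$$

This gives the first assertion. Let $t\to\infty$ for the second. ∎

Set $e=r^{-1}|\dot a|^2+2|\dot\psi|^2$.

**Lemma 3.3**: *On a cylinder, $\Delta=\int e$. On the $\sigma$-ramp with $r\ge c_0/\sigma$, one has $\Delta\ge\frac12\int e+c_0^{-1}\sigma\mathcal E(0)$. In both cases,*

$$\mathcal E(t')\le c_0\big(\mathcal E(t)+\Delta\,(1+|t-t'|)\big)\quad\text{for all }t,t'.$$

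*Proof of Lemma 3.3*: By (2.3), $|\iota_{\partial_s}G|\le c_0(ue)^{1/2}$. Let $E(s)$ be the value of $E$ on $\{s\}\times M$. As $G$ is closed, $|E'(s)|\le c_0\int_M(ue)^{1/2}$.

Write $\bar E(t)$ and $\bar e(t)$ for the integrals of $E$ and $e$ against $e^{-\epsilon|s-t|}$. Each of the three quantities

$$|\bar E'(t)|,\qquad |E(t)-\tfrac\epsilon2\bar E(t)|,\qquad \Big|\int\chi\,G\wedge\hat\omega-\bar E(t)\Big|$$

is then at most $c_0(\mathcal E(t)\bar e(t))^{1/2}$. With Lemma 3.1, this gives

$$\mathcal E(t)\le c_0(\bar E(t)+\bar e(t)),\qquad \mathcal E(t)\le c_0E(t)+c_0^2\,\bar e(t),\tag{3.3}$$

where the first inequality uses $|\bar E|$ in place of $\bar E$ if the latter is negative.

On a cylinder, (2.5) is the upward gradient flow of $\mathfrak a$, and $\frac d{ds}\mathfrak a=\int_Me$. On the ramp, $\mathcal D_a$ differs from $\partial_s+D_a$ by a bounded endomorphism that is supported in $0\le s\le1$ and annihilates $\psi_0$. Thus (2.4) gives

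$$\tfrac d{ds}\mathfrak a=\int_Me+\sigma\varsigma'E+\mathfrak r,\qquad |\mathfrak r|\le c_0\int_M|\beta|(|\nabla\alpha|+|\nabla\beta|+|\beta|),$$

with $\mathfrak r$ supported in $[0,1]$. Lemma 3.1 bounds $\int|\mathfrak r|$ by $c_0r^{-1}\mathcal E(0)$. By (3.3), $\int\varsigma'E\ge c_0^{-1}\mathcal E(0)-c_0\int e$. As $\sigma\le\sigma_0$ is small, the bound on $\Delta$ follows.

Finally, $f=|\bar E|+2\Delta$ obeys $\mathcal E\le c_0f$ and $|f'|\le c_0(f\bar e)^{1/2}$. So $f^{1/2}$ changes by at most $c_0(\Delta|t-t'|)^{1/2}$ between $t$ and $t'$. ∎

Let $J$ be the almost complex structure on $\mathbb R\times M$ with $J\partial_s=v$ and $J=j$ on $\ker\lambda$. As $r\to\infty$, the structure on the $\sigma$-ramp converges to a structure $J_\sigma$ that equals $J$ where $s\le0$.

A *curve* below is a closed pseudoholomorphic subvariety with locally finite area and positive integer weights. Curves converge as currents, and by the monotonicity formula their supports then converge locally in the Hausdorff sense. Write $Y+t$ for the translate of $Y$ by $t$.

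A curve for $J$ or $J_\sigma$ has no compact component. Indeed, the exact form $d(\upsilon+\sigma\varsigma\lambda)$ is non-negative on $J_\sigma$-lines, and positive on all but the line through $\partial_s$. The case $\sigma=0$ covers $J$.

**Lemma 3.4**: *Fix $t$ and $A\ge1$. Consider a sequence of instantons with $r\to\infty$, $\Delta\le A$ and $\mathcal E^*(t)=\epsilon_*$, either on cylinders with $\sigma\to0$ or on a fixed $\sigma$-ramp. Along a subsequence, $G/2\pi$ converges to a curve $Y$ for $J$, respectively $J_\sigma$. It is exact as a current, and:*

- *$Y$ lies in $\{s\ge t\}$ and meets $\{s\le t+c_A\}$, where $c_A$ depends only on $A$.*
- *The area of $Y$ in $\{|s-t'|\le1\}$ is at most $c_0A(1+|t-t'|)$. For the ramp, it is also at most $c_0A(\sigma^{-1}+|t'|)$.*
- *$\int_Y\omega\le A$, where for the ramp the integral is taken over $\{s<0\}$.*

*Proof of Lemma 3.4*: Lemma 3.3 bounds $\mathcal E(t')$ by the expressions in the second bullet.

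Theorem 1.2(i) of [PPS] says the following. On a closed manifold, if $|\alpha|\le1$, $r\to\infty$ and $\int u$ is bounded, then $G/2\pi$ subconverges to an integral cycle of codimension two. To apply it, divide $\alpha$ by $1+c_0r^{-1}$, double a slab $[-T,T]\times M$ by reflection in temporal gauge, and smooth the result. A diagonal argument gives a locally integral cycle $Y$. It is exact because each $G$ is.

The $(0,2)$ part of $G$ is at most $c_0(|\nabla\alpha||\bar\partial\alpha|+r|w||\beta|)$. By Lemma 3.1, this and the negative part of (3.1) tend to zero in $L^1_{loc}$. So the tangent planes of $Y$ are positively oriented complex lines. Such an integral cycle in an almost complex 4-manifold is a pseudoholomorphic curve [RT].

The area of $Y$ in $\{|s-t'|\le1\}$ is at most $c_0\epsilon_*$ when $t'\le t$. Fix $\epsilon_*$ so small that the monotonicity formula then keeps $Y$ out of $\{s\le t\}$. On the other hand, Lemma 3.2 gives $\mathcal E(t)\ge\epsilon_*/c_0$, and so $\int\chi G\wedge\hat\omega\ge\epsilon_*/c_0$. Since $\mathcal E(\cdot)$ grows at most linearly, at least half of this lower bound comes from $\{|s-t|\le c_A\}$. This proves the first bullet.

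For the last bullet, differentiate (2.4) in $s$ where $p$ is constant. The left side gives $\int_Me$. The first term on the right gives $\int_M\iota_{\partial_s}G\wedge\omega$. So it suffices to show that the other terms give zero in the limit, as distributions in $s$. This is clear for $\sigma E$, for $\mathfrak b$, and for $r^{-1}\int(a+\theta)\wedge\varpi$, whose derivative is $r^{-1}\int\iota_{\partial_s}G\wedge\varpi$.

The remaining term is $r^{-1}\int a\wedge da$. For any $\delta>0$,

$$\Big|\int_Ma\wedge da\Big|\le\delta\|da\|_{L^2}^2+c_\delta\|da\|_{H^{-3}}^2 .$$

The restriction of $G$ to $\{s\}\times M$ has $s$-derivative $d\iota_{\partial_s}G$. It is therefore bounded in $H^{-3}$, locally uniformly in $s$. Also $\|d\theta\|_{H^{-3}}^2\le c_0\int_Mu$. So on a bounded interval, $r^{-1}\int a\wedge da$ has $L^1$ norm $O(\delta+c_\delta r^{-1})$. ∎

Lemma 3.2 and the cylinder case of Lemma 3.4 also hold, with the same proofs, when the direction of $s$ is reversed.

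**Lemma 3.5**: *Suppose that $v$ is minimal. Let $Z$ be a $J$-curve in $\{s<0\}$ that meets every sufficiently low level. Assume that $\int_Z\omega<\infty$ and that the area of $Z$ in $\{|s-t|\le1\}$ is $O(|t|)$.*

- *For any $J$-curve $Y$, all but countably many of the translates $Y+\tau$ meet $Z$ only at isolated points.*
- *There is a sequence $t_k\to-\infty$ with the following property. Suppose that $Y_k$ are curves such that, along a subsequence, $Y_k-t_k$ converges to a non-empty $J$-curve on which $s$ is bounded below. Then for each $\tau$, the number of points of $(Y_k+\tau)\cap Z$ within some fixed distance of the level $t_k$ tends to infinity along this subsequence.*

*Proof of Lemma 3.5*: The product of $(-\infty,0)$ with an orbit is a dense, immersed $J$-curve. By unique continuation, $Z$ contains no open piece of it, and so meets it in a countable set. Choose a countable dense subset of $Y$. For all but countably many $\tau$, none of its points translates into $Z$. This gives the first bullet.

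For any fixed $\ell$, the products

$$\mathrm{area}(Z\cap\{|s+i|\le\ell\})\cdot\int_{Z\cap\{|s+i|\le\ell\}}\omega,\qquad i\in\mathbb N,$$

have lower limit zero, because the first factor is $O(i)$ and the second is summable. Choose $t_k$ diagonally, so that these products tend to zero along $i=-t_k$ for every $\ell$. Put $Z_k=Z-t_k$.

Consider a flow box $Q\times D$. Here $Q$ is a rectangle with coordinates $(s,x)$ such that $v=\partial_x$, and $D$ is a disk. Let $\pi$ be the projection to $D$. On a $J$-curve, $|d\pi|^2$ is bounded by a multiple of the density of $\omega$. Hence

$$\int_{Z_k}|d\pi|\to0\tag{3.4}$$

on a slightly larger box.

Fix $y\in D$ and a small $\rho>0$. By (3.4) and the coarea formula, $|\pi-y|$ has regular values $\rho_k\in(\rho,2\rho)$ on $Z_k$ whose level sets have length tending to zero. Along such a level set $d\pi\ne0$, so $\pi$ is a local diffeomorphism there. A closed component thus covers the circle of radius $\rho_k$. Any other component leaves the larger box. So every component that meets $Q\times D$ has length bounded below, and for large $k$ there is none.

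Consequently, the piece of $Z_k$ in $Q\times\{|\pi-y|<\rho_k\}$ has a well defined degree over $Q$. By (3.4), this degree times the area of $Q$ differs from the area of the piece by $o(1)$. If $Z_k$ accumulates at an interior point of $Q\times\{y\}$, then the degree is positive, by the monotonicity formula. The piece then projects onto $Q$.

As $\rho$ is arbitrary, any Hausdorff limit of the $Z_k$ is invariant under translation and under the flow. It is non-empty, so by minimality it is all of $\mathbb R\times M$. Thus the degree above is positive for every $y$ and all large $k$.

Now let $Y_*$ be the limit of $Y_k+\tau-t_k$. As $s$ is bounded below on $Y_*$, this curve has a smooth point where it is not tangent to $\partial_s$. Choose a box $Q\times D$ in which $Y_*$ is a multiple of a graph over $D$ that avoids $\partial Q\times D$. For large $k$, the curve $Y_k+\tau-t_k$ also avoids $\partial Q\times D$, and has positive degree over $D$. Its intersection number with any of the pieces of $Z_k$ above is the product of the two degrees. Since $D$ contains arbitrarily many disjoint disks, the second bullet follows. ∎

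*Proof of Proposition 2.1*: Consider non-empty $J$-curves in $\mathbb R\times M$ that have finite integral of $\omega$, and area $O(1+|t|)$ in $\{|s-t|\le1\}$. There cannot be one such curve $Y$ on which $s$ is bounded below and another, $Z$, on which $s$ is bounded above.

Indeed, $(Y+\tau)\cap Z$ would be compact. The intersection number would then be independent of $\tau$, and zero for large $\tau$. But Lemma 3.5 with $Y_k=Y+t_k$, and positivity of intersections, would make it positive. After reversing the orientation if necessary, we may therefore assume that no such $Z$ exists.

Suppose that the first bullet fails for a sequence with $\sigma\to0$ and $r\to\infty$. By Lemma 3.2, the instantons can be translated so that $\sup_{t\ge0}\mathcal E(t)=\epsilon_*$. The reversed version of Lemma 3.4 then gives a curve of the excluded kind.

Now fix $\sigma$, and suppose that the second bullet fails for every choice of $t_*$. Lemma 3.4 gives a $J_\sigma$-curve $Y^t$ for each $t<0$. Its area on any compact set is bounded independently of $t$. As $Y^t$ has no compact components, it meets every level above $t+c_A$. So a subsequence with $t\to-\infty$ converges to an exact curve $Z$ to which Lemma 3.5 applies.

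Let $t_k$ be the sequence from that lemma, and put $Y_k=Y^{t_k}$. Pass to a subsequence so that both $Y_k$ and $Y_k-t_k$ converge. Call the first limit $Y_\infty$. The second is non-empty and lies in $\{s\ge0\}$.

Choose $\tau<0$ so that $Y_\infty+\tau$ and every $Y_k+\tau$ meet $Z$ only at isolated points of $\{s<\tau\}$. Choose a thin closed slab in $\{s<\tau\}$ that contains no point of $(Y_\infty+\tau)\cap Z$. In this slab, the curves $Y_k+\tau$ with $k$ large stay a fixed distance from $Z$.

Let $d\mu$ be a smooth Poincaré dual of $Z$, supported much closer to $Z$ than this distance. Let $\zeta(s)$ equal 1 below the slab and 0 above it. The intersection number of $Y_k+\tau$ with $Z$ below the slab is

$$\int_{Y_k+\tau}\zeta\,d\mu=-\int_{Y_k+\tau}d\zeta\wedge\mu .$$

The right side is bounded independently of $k$. By Lemma 3.5 and positivity of intersections, the left side tends to infinity. This is a contradiction. ∎

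## 4. Input for Proposition 2.1

After a small generic tame perturbation of $\mathfrak a$, Kronheimer and Mrowka associate two complexes, $\check C$ and $\hat C$, to (2.2). Both have the irreducible solutions as generators. A reducible solution contributes a generator for each eigenvalue of its Dirac operator, the positive eigenvalues to one complex and the negative ones to the other.

We use the cochain versions. Their differential $\partial$ runs from the $s\to+\infty$ limit of a trajectory to its $s\to-\infty$ limit, and so does not raise the action. Write $C$ for either complex and $H$ for its homology. Write $C^{<L}$ and $H^{<L}$ for the subcomplex spanned by generators of action less than $L$, and its homology.

Solutions are identified only by those gauge transformations whose class has zero cup product with $c_1(K^{-1})$. Then $\mathfrak a$ and $\mathfrak{cs}$ are well defined. The complex is $\mathbb Z$-graded and finitely generated in each degree. If $c_1(K^{-1})$ is not torsion, it is the periodic lift of the usual complex.

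The extended Hessian at $\mathfrak c=(a,\psi)$ is $\mathfrak L_{\mathfrak c}=\mathfrak D_a+\mathfrak m_\psi$. It acts on triples of a real 1-form, a real function and a spinor. Here

$$\mathfrak D_a(b,\phi,\eta)=(*db-d\phi,\,-d^*b,\,D_a\eta),$$

and $\mathfrak m_\psi$ is the symmetric off-diagonal endomorphism that sends $(b,\phi)$ to $-i(2R)^{1/2}(\mathrm{cl}(b)+\phi)\psi$. The symbol of $\mathfrak D_a$ anticommutes with $\mathfrak m_\psi$, and so

$$\mathfrak L_{\mathfrak o}^2=\mathfrak D_0^2+2R+O(R^{1/2}).\tag{4.1}$$

Take $R_0$ so large that $|\mathfrak L_{\mathfrak o}|\ge10$. Then $\mathfrak o$ is a non-degenerate generator. Give it degree zero, and let $\partial$ have degree $-1$. Let $\mathrm{sf}(\mathfrak c)$ be the spectral flow from $\mathfrak L_{\mathfrak o}$ to $\mathfrak L_{\mathfrak c}$. Up to a universal sign, this is the degree when $\mathfrak c$ is non-degenerate and irreducible.

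**Proposition 4.1**: *There exists $\kappa\ge1$ with the following property. For each $\sigma$ with $|\sigma|\le\sigma_0/2$, one of the two complexes can be chosen so that the following holds. Let $r\ge\kappa$, $L\ge\kappa$ and $p=(r,r,\sigma)$, and let the perturbation be sufficiently small. Then, in degrees between $-3$ and $3$:*

- *The map $H^{<-L-\kappa}\to H^{<-L}$ is zero.*
- *The map $H^{<L}\to H$ is onto, and its kernel maps to zero in $H^{<L+\kappa}$.*

This is a bound of the type that Usher [U] calls boundary depth. The proof follows [T1] and [T2] in differentiating the action with respect to $r$. The resulting term $\mathfrak{cs}/r^2$ is offset by changing $\sigma$, in which the action is monotone, as in Struwe's method [S].

For this, $\mathfrak{cs}$ must be bounded by a multiple of $\mathcal E+1$. The spectral flow estimates of [T2] and [CS], the latter with error $O(r^{3/2})$, do not give such a bound. It is obtained below by holding $R$ fixed as $r$ grows, and this is the reason for the metrics in (2.1).

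**Lemma 4.2**: *If $R_0$ is large, then at a solution of (2.2) the derivatives of $\mathfrak a$ with respect to the parameters obey*

- $c_0^{-1}\mathcal E\le\partial_\sigma\mathfrak a\le c_0\mathcal E$.
- $|r^2\partial_r\mathfrak a-\frac12\mathfrak{cs}|\le c_0(\mathcal E+1)$.
- $|\partial_R\mathfrak a|\le c_0R^{-3/2}$.

*Proof of Lemma 4.2*: Differentiate (2.4). Note that $E$ is comparable to $\mathcal E$, and that $|\int\theta\wedge\varpi|\le c_0\mathcal E^{1/2}$. So only $\mathfrak b$ needs attention.

The integrand of $\mathfrak b$ pairs $\beta$ with $(\nabla\alpha,\nabla\beta,\beta)$. Measured with $g_p$, the derivative of its coefficients by $r\partial_r$ is bounded, and their derivative by $\partial_\sigma$ is $O(n^{1/2})$. Lemma 3.1 gives

$$\int|\beta|(|\nabla\alpha|+|\nabla\beta|+|\beta|)\le c_0R^{-1}\mathcal E.$$

So $|\partial_\sigma\mathfrak b|\le c_0R^{-1}\mathcal E$ and $r^2|\partial_r\mathfrak b|\le c_0\mathcal E$. This proves the first two bullets.

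When only $R$ varies, $v_p$ is fixed, and the $K^{-1}$ component of $D_a(\alpha\psi_0)$ is just rescaled by $n^{-1/2}$. At a solution, $D_a(\alpha\psi_0)=-D_a\beta$. Hence

$$R|\partial_R\mathfrak b|\le c_0n^{-1}\int|\beta|(|\nabla\beta|+|\beta|)\le c_0n^{-1}R^{-3/2}\mathcal E\le c_0R^{-1/2}.\qquad∎$$

The number $R_0$ is now fixed, and constants may depend on it. The next lemma is a localized version of the bound on eta invariants by volume due to Cheeger and Gromov [CG].

**Lemma 4.3**: *There is a universal constant $\gamma\ne0$ such that every solution $\mathfrak c$ of (2.2) with $R=R_0$, reducible or not, obeys*

$$|\mathrm{sf}(\mathfrak c)-\gamma\,\mathfrak{cs}|+\dim\ker\mathfrak L_{\mathfrak c}\le c_0(\mathcal E+1).$$

*Proof of Lemma 4.3*: There are three steps.

*Step 1.* The geometry is bounded, and so are $\psi$ and $da$. Elliptic regularity then bounds all of their covariant derivatives. Fix a small $\delta>0$. Let $B$ be the set where $u+|\beta|^2\ge\delta$, and let $B_k$ be its $k$-neighborhood. Since $u+|\beta|^2$ is uniformly Lipschitz, $B_2$ is covered by $N\le c_0\mathcal E$ unit balls.

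Off $B$, use the gauge in which $\alpha>0$. There $|\mathfrak c-\mathfrak o|^2\le c_0(u+|\beta|^2)$. Let $\zeta$ be a cut-off function that is 0 on $B$ and 1 off $B_1$, with $|d\zeta|\le2$ and bounded higher derivatives. Put

$$\mathfrak c'=(a',\psi')=\mathfrak c-\zeta(\mathfrak c-\mathfrak o).$$

This configuration is gauge equivalent to $\mathfrak o$ off $B_1$. If $\delta$ is small, then $\|\mathfrak L_{\mathfrak c}-\mathfrak L_{\mathfrak c'}\|<1$, and off $B$ both operators differ from $\mathfrak L_{\mathfrak o}$ by less than 1.

Let $\mathfrak L$ be either operator, and let $\eta$ be an eigenvector with eigenvalue in $[-1,1]$. Then

$$9\|\zeta\eta\|\le\|\mathfrak L(\zeta\eta)\|\le3\|\eta\|.$$

So a fixed fraction of the mass of $\eta$ lies in $B_1$. By elliptic estimates, the integral kernel of the spectral projection for $[-1,1]$ is bounded. Hence there are at most $c_0N$ such eigenvalues. This bounds both $\dim\ker\mathfrak L_{\mathfrak c}$ and $|\mathrm{sf}(\mathfrak c)-\mathrm{sf}(\mathfrak c')|$.

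The squared $L^2$ norms of $a-a'$, $da$ and $da'$ are at most $c_0\mathcal E$. Write $\varpi_p-\varpi=db$ with $b$ as in Section 2. Then $\int a\wedge db=\int b\wedge G-\int db\wedge\theta$. It follows that

$$\Big|\mathfrak{cs}-\int a'\wedge(da'+2\varpi_p)\Big|\le c_0(\mathcal E+1).\tag{4.2}$$

*Step 2.* For $t\in[0,1]$, let $P=\mathfrak D_0+t\mathfrak m_{\psi_0}$ and $P'=\mathfrak D_{a'}+t\mathfrak m_{\psi'}$. A gauge transformation $g$ identifies these operators off $B_1$. Let $S,S'$ be bounded endomorphisms that $g$ also identifies, and let $f$ be a Schwartz function. Then

$$|\mathrm{Tr}\,Sf(P)-\mathrm{Tr}\,S'f(P')|\le c_0N,\tag{4.3}$$

with a constant that depends on $f$ and on the bounds for $S,S'$.

To prove this, put $V=\zeta'g$, where $\zeta'$ is a cut-off function that is 0 on $B_1$ and 1 off $B_2$. Then $W=VP-P'V$ is a bounded endomorphism supported in $B_2$. Write $f=f_1f_2$ with $f_2(x)=(1+x^2)^{-2}$. The inclusion $H^4\to L^2$ on a 3-ball is of trace class. So the product of $f_i(P)$ or $f_i(P')$ with the characteristic function of $B_2$ has trace norm at most $c_0N$.

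By Duhamel's formula, $Vf_i(P)-f_i(P')V$ is an integral of operators $e^{ixP'}We^{iyP}$ against a measure of mass at most $\int|\xi\hat f_i(\xi)|\,d\xi$. The product rule now shows that $Vf(P)-f(P')V$ has trace norm at most $c_0N$. So, up to errors of size $c_0N$,

$$\mathrm{Tr}\,Sf(P)\approx\mathrm{Tr}\,SV^*Vf(P)\approx\mathrm{Tr}\,VSV^*f(P')\approx\mathrm{Tr}\,S'f(P').$$

*Step 3.* Let $h(x)=\frac12\mathrm{sign}(x)\,\mathrm{erfc}|x|$, with $h(0)=\frac12$. Differentiating the eigenvalues shows that the spectral flow of a path $P_t$ is

$$\mathrm{Tr}\,h(P_1)-\mathrm{Tr}\,h(P_0)+\pi^{-1/2}\int_0^1\mathrm{Tr}(\dot P_te^{-P_t^2})\,dt .$$

Use this formula from $\mathfrak L_{\mathfrak o}$ to $\mathfrak D_0$ and from $\mathfrak D_{a'}$ to $\mathfrak L_{\mathfrak c'}$. Use the Atiyah-Patodi-Singer formula [APS] from $\mathfrak D_0$ to $\mathfrak D_{a'}$. The sum is

$$\mathrm{sf}(\mathfrak c')=\gamma\int a'\wedge(da'+2\varpi_p)+\Xi(\mathfrak c')-\Xi(\mathfrak o),$$

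where

$$\Xi(a,\psi)=\mathrm{Tr}\,h(\mathfrak L_{(a,\psi)})+\pi^{-1/2}\int_0^1\mathrm{Tr}\big(\mathfrak m_\psi e^{-(\mathfrak D_a+t\mathfrak m_\psi)^2}\big)dt+\pi^{-1/2}\int_0^1t^{-1/2}\,\mathrm{Tr}_{\mathbb C}\big(D_ae^{-tD_a^2}\big)dt .$$

The function $h$ is a Schwartz function plus a bounded function supported in $[-1,1]$. By Step 1 and (4.3), the first two terms of $\Xi$ therefore differ by at most $c_0N$ between $\mathfrak c'$ and $\mathfrak o$.

In the third term, the pointwise trace is $O(t^{1/2})$ by the theorem of Bismut and Freed [BF]. This comes from the local heat expansion, so the bound is uniform under bounded geometry. At distance $d\ge1$ from $B_1$, finite propagation speed shows that the two pointwise traces differ by at most $c_0e^{-d^2/(c_0t)}$. Volume grows at most exponentially, so the third terms also differ by at most $c_0N$. With (4.2), this proves the lemma. ∎

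Complexes for different parameters are related by the continuation maps of [KM1, §§25–26]. These induce isomorphisms on $H$, and they compose up to chain homotopy. A *step* of length $\tau$ is the continuation map $C(p)\to C(p')$, where $|p'-p|=\tau$, defined by data that differ from a product by $O(\tau)$ on $[0,1]\times M$. The perturbations needed for transversality are taken to be $o(\tau)$.

**Lemma 4.4**: *Consider steps $C(p_k)\to C(p_k')$ of length $\tau_k\to0$, with $p_k\to p$ and $(p'_k-p_k)/\tau_k\to\dot p$. Suppose that the generator $y_k$ appears in the image of a generator $x_k$ of bounded degree, and that $\liminf(\mathfrak a(y_k)-\mathfrak a(x_k))\ge0$. Then, along a subsequence:*

- *$\mathfrak a(y_k)-\mathfrak a(x_k)\le\tau_k\,\partial_{\dot p}\mathfrak a(\mathfrak c)+o(\tau_k)$ for some solution $\mathfrak c$ with parameter $p$.*
- *If $x_k$ converges to an isolated solution, then that solution is $\mathfrak c$.*

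*Moreover, two composites of at most two steps with the same endpoints are related by a chain homotopy that raises the action by at most $O(\tau)$.*

*Proof of Lemma 4.4*: The trajectory $\mathfrak d_k$ from $x_k$ to $y_k$ has drop bounded from above. By [KM1, §24.5], it subconverges on compact sets. Differentiating $\mathfrak a$ along it gives

$$\mathfrak a(x_k)-\mathfrak a(y_k)=\|\dot{\mathfrak d}_k\|^2+\int_0^1(\partial_s\mathfrak a)(\mathfrak d_k)\,ds+O(\tau_k\|\dot{\mathfrak d}_k\|)+o(\tau_k).$$

Here the norm is the $L^2$ norm used for the gradient flow, and $\partial_s\mathfrak a=O(\tau_k)$ is the derivative through the parameter. It follows that $\|\dot{\mathfrak d}_k\|\to0$. So the limit is a constant solution $\mathfrak c$, and the first bullet holds. A trajectory needs a definite amount of energy to leave a neighborhood of an isolated solution, and this gives the second.

The same identity, with two transition regions, applies to the trajectories counted by the chain homotopy. ∎

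*Proof of Proposition 4.1*: Call a solution *relevant* if it is a limit of generators with degrees between $-5$ and $5$, as the parameters converge and the perturbation tends to zero. Consider the rectangle of parameters

$$(\rho,\,R_0,\,\sigma+b/\rho),\qquad r_0\le\rho\le r,\quad |b|\le b_0 .$$

The constants $b_0$, $r_0$ and $\kappa_i$ below are independent of $r$, $\sigma$ and $L$.

*Step 1: The sides of the rectangle.* A limit of irreducible generators with degrees in $[-5,5]$ has $|\mathrm{sf}|\le5+\dim\ker\mathfrak L$. By Lemmas 4.3 and 4.2, it obeys $|\partial_r\mathfrak a|\le\kappa_1\rho^{-2}(\mathcal E+1)$. In view of the first bullet of Lemma 4.2, we can fix $b_0$ so that such a solution obeys

$$\pm\frac{d\mathfrak a}{d\rho}\le\kappa_1\rho^{-2}\quad\text{on the side }b=\pm b_0 .\tag{4.4}$$

Then fix $r_0$ much larger than $R_0$, $\kappa_1$ and $b_0/\sigma_0$.

*Step 2: Reducible solutions.* These exist only if $c_1(K^{-1})$ is torsion, and then $\varpi=0$. Put

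$$\mathfrak h(\sigma)=\int_M(\upsilon+\sigma\lambda)\wedge(\omega+\sigma d\lambda).$$

On the rectangle, a reducible solution has

$$\mathfrak a=\tfrac12\rho\,\mathfrak h(\sigma+b/\rho)=\tfrac12\rho\,\mathfrak h(\sigma)+O(1),\qquad \mathfrak{cs}=2\rho\,\mathfrak a,\qquad\mathcal E\le c_0\rho .$$

By Lemma 4.3, there is $\kappa_2$ such that $|\mathfrak a|\ge\kappa_2$ implies $|\mathrm{sf}|\ge\dim\ker\mathfrak L+\rho$, with the sign of $\mathrm{sf}$ that of $\gamma\,\mathfrak h(\sigma)$.

The generators that such a solution contributes start near degree $\pm\mathrm{sf}$. They run upward in one complex and downward in the other. Choose the complex in which they run away from zero; either will do if $\mathfrak h(\sigma)=0$ or there are no reducibles. Then every relevant solution with $|\mathfrak a|\ge\kappa_2$ is irreducible.

*Step 3: Moving along the sides.* Take constants $L_\pm$ with $|L_\pm|\ge\kappa_2+2$, and put $\ell_\pm(\rho)=L_\pm\mp2\kappa_1/\rho$. Add to $\mathfrak a$ a smooth family of tame perturbations. By compactness, it can be taken so small that the inequalities above persist with negligible loss.

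Choose the family generically, so that the irreducible solutions over each side form a 1-manifold [KM1, §12.5]. A degenerate solution is a critical point of $\rho$ on this manifold, and hence also of $\mathfrak a-\ell_\pm$. By Sard's theorem, a small change of $L_\pm$ makes every irreducible solution with $\mathfrak a=\ell_\pm(\rho)$ non-degenerate.

In degrees $[-5,5]$, every sufficiently short step that increases $\rho$ on the side $b=b_0$ now sends $C^{<\ell_+}$ to $C^{<\ell_+}$. Otherwise, Lemma 4.4 would produce a relevant solution with $\mathfrak a=\ell_+$ and $d\mathfrak a/d\rho\ge2\kappa_1\rho^{-2}$, contrary to (4.4). In the same way, short steps that decrease $\rho$ on the side $b=-b_0$ send $C^{<\ell_-}$ to $C^{<\ell_-}$.

*Step 4: Crossing the rectangle.* At every solution, $|\partial_b\mathfrak a|\le c_0\mathcal E/\rho\le c_0$. Subdivide the rectangle by a fine grid. By Lemma 4.4, the steps from $b=-b_0$ to $b=b_0$ raise the action by at most some constant $\kappa_3$ in total. Assume that $L_+\ge L_-+\kappa_3+3$.

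Let $\Phi_\rho$ be the composite that descends the side $b=-b_0$ from $r$ to $\rho$, crosses the rectangle, and climbs back to $r$ on the side $b=b_0$. It sends $C^{<\ell_-(r)}$ to $C^{<\ell_+(r)}$.

The paths for consecutive grid values of $\rho$ differ by a sequence of moves. Each move either cancels a step against its reverse or pushes the path across one grid square. The chain homotopy for a move consists of the descent, the horizontal steps of at most one crossing, a bounded number of maps that raise the action by $O(\tau)$, and the climb. So it also sends $C^{<\ell_-(r)}$ to $C^{<\ell_+(r)}$, and so does the sum of all these homotopies.

Thus $\Phi_{r_0}$ and the direct crossing $\Phi_r$ induce the same map $H^{<\ell_-(r)}\to H^{<\ell_+(r)}$ in degrees $[-3,3]$.

*Step 5: Conclusion.* Join $p=(r,r,\sigma)$ to $(r,R_0,\sigma)$ by changing $R$. The bound for $\partial_R\mathfrak a$ in Lemma 4.2 is integrable. So short steps along this segment, in either direction, raise the action by at most $c_0$ in total.

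Start at $p$, go to the corner $(\rho,b)=(r,-b_0)$, apply $\Phi_r$, and return to $p$. This loop retraces itself. It is therefore homotopic to the identity by a homotopy that raises the action by a bounded amount. By Step 4, $\Phi_r$ can be replaced here by $\Phi_{r_0}$.

Let $p_0$ be the corner $(r_0,-b_0)$. We have found $\kappa_4$ such that, whenever $|L|\ge3\kappa_4$, the map induced by inclusion factors through continuation maps as

$$H^{<L}(p)\to H^{<L+\kappa_4}(p_0)\to H^{<L+2\kappa_4}(p).$$

The parameter $p_0$ lies in a fixed compact set, so its generators in degrees $[-5,5]$ have bounded action. The middle group is thus zero for $L\ll0$, which gives the first bullet. It is all of $H$ for $L\gg0$. Since continuation maps are isomorphisms on $H$, this gives the second. ∎

## 5. Proof of Theorems 1 and 2

*Proof of Theorem 1*: Reversing the orientation replaces $HM(M)$ by its dual, and does not affect the conclusion. So choose the orientation as in Proposition 2.1.

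Take $\kappa$ from Proposition 4.1 and put $A=3\kappa+1$. Choose $\sigma>0$ and $t_*$ as in Proposition 2.1, with $\mathfrak h(\sigma)\ne0$. This is possible because $\mathfrak h'(0)=2\int\Omega>0$. Take $r$ large. Then no reducible solution for $p=(r,r,\sigma)$ has action in $[-A,A]$. Let $C$ be the complex supplied by Proposition 4.1, and take all perturbations very small.

Let $T$ stand for $U$ or for the operator of a loop in $M$. Between irreducible generators, $T$ counts the trajectories whose restriction to a slab lies in a generic submanifold $V_T$ of codimension 2 or 1 [KMOS], [T3]. Take $V_T$ close to the set where $\alpha$ vanishes at a base point, or where the holonomy of $a$ around the loop is $-1$. Then $V_T$ misses a neighborhood of $\mathfrak o$.

*Step 1: A cycle.* There is no non-constant perturbed trajectory from $\mathfrak o$ with drop at most $3\kappa$. Otherwise, as $\mathfrak o$ is non-degenerate, letting the perturbation tend to zero would contradict the first bullet of Proposition 2.1. So $\partial\mathfrak o$ and every $T\mathfrak o$ lie in $C^{<-3\kappa}$.

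By Proposition 4.1, $\partial\mathfrak o=\partial y$ with $y\in C^{<-2\kappa}$. Put $z=\mathfrak o+y$. Each $Tz$ is a cycle in $C^{<-2\kappa}$, and so is a boundary. Thus $T[z]=0$ for all $T$.

*Step 2: A cocycle.* Consider the perturbed trajectories on the $\sigma$-ramp, broken ones included, that run from a generator of $C^{<2\kappa}$ to the trivial solution at $s=-\infty$. Extend $\mathcal E^*(t_*)$ to these by letting the supremum range also over any levels that have broken off at $s=-\infty$. This gives a continuous function on the compactified moduli spaces. Call a trajectory *confined* if $\mathcal E^*(t_*)\le\epsilon_*$.

Take a sequence of confined trajectories with perturbations tending to zero. By Lemma 3.2, every limit of their translates towards $s=-\infty$ is trivial. So for small perturbations, confined trajectories are uniformly close to $\mathfrak o$ where $s\ll0$, and they do not break at that end.

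Nor can they have $\mathcal E^*(t_*)=\epsilon_*$, since their limit on the ramp would contradict the second bullet of Proposition 2.1. The confined trajectories therefore form an open and closed subset of each compactified moduli space. They break only at $s=+\infty$, and only along irreducible solutions.

For a generator $x$ of $C^{<2\kappa}$ in degree zero, let $\nu(x)\in\mathbb F$ count the confined trajectories from $x$. Counting the ends of the 1-dimensional moduli spaces gives

$$\nu\circ\partial=0.$$

Next, consider pairs consisting of a confined trajectory and a level $t\in\mathbb R$ at which it meets $V_T$. Let $\nu_T$ count the isolated pairs. The 1-dimensional spaces of pairs have no ends with $t\to-\infty$, because $V_T$ misses a neighborhood of $\mathfrak o$. Their remaining ends give

$$\nu\circ T=\nu_T\circ\partial .$$

By Lemma 3.3, instantons on the ramp have $\Delta\ge0$, with equality only for the trivial one. The calculation that gives (4.1) shows that the linearization at the trivial instanton is invertible; compare [KM2]. Hence $\nu(\mathfrak o)=1$ and $\nu(y)=0$. So $\nu(z)=1$.

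*Step 3: The summand.* Suppose that $[z]=\sum T_i[x_i]$. By Proposition 4.1, the cycles $x_i$ can be taken in $C^{<\kappa}$, and then $z+\sum T_ix_i=\partial x$ with $x\in C^{<2\kappa}$. Applying $\nu$ gives $1=0$.

So $[z]$ lies outside the sum of the images of the operators $T$. Choose a graded complement to $\mathbb F[z]$ in $H$ that contains these images. It is a submodule, and by Step 1 so is $\mathbb F[z]$.

The group $HM(M)$ is the image of the map between the homologies of the two complexes, and $U$ is invertible on the third group of the associated exact triangle [KM1, §3]. If $H$ is the source of this map, then its kernel lies in the image of $U$, and the summand descends to $HM(M)$. If $H$ is the target, then $[z]$ lies in $HM(M)$ because $U[z]=0$, and it spans a summand there.

It remains to identify the grading of $\mathfrak o$. Formula (4.1) holds for any metric, connection and unit spinor. So this grading depends only on the homotopy class of the plane field $\ker\lambda$. Every such class contains a positive contact structure. In the contact case, $\mathfrak o$ represents the contact invariant [T3], whose grading is the class of the plane field [KMOS]. ∎

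*Proof of Theorem 2*: The third bullet is immediate from Theorem 1. The second follows from the adjunction inequality [KM1, §40]: the Floer groups of a $\mathrm{Spin}_{\mathbb C}$ structure vanish if its first Chern class exceeds $2g-2$ in absolute value on an embedded surface of genus $g\ge1$.

For the first bullet, lift $v$ to a connected, finite, regular cover. The deck translates of a minimal set of the lift are equal or disjoint, and they fill the cover. By connectedness, the lift is minimal. It is also exact. So Theorem 1 applies to every connected finite cover of $M$. No such cover is an L-space, and in particular $\pi_1(M)$ is infinite.

Suppose that $\pi_2(M)\ne0$. Then $M$ contains a non-separating sphere, or else $M=M_1\#M_2$ with both fundamental groups non-trivial. In the latter case these groups are residually finite, and so have non-trivial finite quotients $\Gamma_1$ and $\Gamma_2$. The cover of $M$ with deck group $\Gamma_1\times\Gamma_2$ then contains a non-separating sphere.

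In either case, some finite cover has the form $N\#(S^1\times S^2)$. Its reduced Floer group is free over the exterior algebra on the class of $S^1\times\{\mathrm{pt}\}$, by [OS1, §6] and [KLT]. It thus has no summand $\mathbb F$, contrary to Theorem 1. So $\pi_2(M)=0$, and $M$ is aspherical. ∎

## 6. An example: The horocycle flow on a homology sphere

Let $\Gamma\subset PSL(2;\mathbb R)$ be the $(2,3,7)$ triangle group. The quotient $M=\Gamma\backslash PSL(2;\mathbb R)$ is the Brieskorn homology sphere $\Sigma(2,3,7)$. Its horocycle flow preserves volume, and it is minimal by Hedlund's theorem [H]. Meanwhile, $HM(M)=\mathbb F$.

So "L-space" cannot be replaced by "homology sphere" in Theorem 1, and the summand that the theorem provides can be the whole group. The third bullet of Theorem 2 has the following consequence here.

**Corollary 6.1**: *Every smooth, minimal, volume preserving vector field on $\Sigma(2,3,7)$ is homotopic, through nowhere zero fields, to the generator of the horocycle flow.*

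The horocycle flow has $s_v=0$ [T1, §6]. Theorem 1 does not decide whether an exact minimal field can have $s_v\ne0$.
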